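\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textheight=8.9in, textwidth=6.5in]{geometry}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tam}{\mathrm{Tam}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\sgn}{\mathrm{sgn}}
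\newcommand{\leg}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\numberwithin{equation}{section}

\begin{document}
\title[Shafarevich--Tate groups of Mordell curves]{The average order of the Shafarevich--Tate groups\\ of Mordell curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analog for elliptic curves of Gauss's mean value formula for class numbers. For the Mordell curves $E_k: y^2=x^3+k$ of analytic rank zero, with $k$ sixth-power-free, we show unconditionally that
$$\sum_{0<\pm k\leq X}|\Sh(E_k)|\sim C_{\pm}X^{7/6},$$
where $C_+\approx 0.117$ and $C_-\approx 0.231$ are given by explicit Euler products. We obtain a companion formula in rank one. We also determine the mean central $L$-value of the curves $x^3+y^3=m$ over cube-free $m$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Class numbers of imaginary quadratic orders behave erratically, but their average does not. Gauss asserted, and Lipschitz and Mertens proved, that their sum over discriminants of size at most $X$ is asymptotic to a constant multiple of $X^{3/2}$. Siegel \cite{Siegel} proved the real quadratic version, in which the class number is multiplied by the regulator.

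For an elliptic curve $E/\Q$, the role of the class group is played by the Shafarevich--Tate group $\Sh(E)$. Delaunay \cite{Delaunay} conjectured asymptotic formulas for the average of $|\Sh(E)|$ over quadratic twists of rank zero, and D\k{a}browski and Szymaszkiewicz \cite{DS} studied the question numerically for cubic twists. Radziwi\l\l\ and Soundararajan \cite{RS} proved upper bounds for small moments of the analytic order of $\Sh(E)$ in quadratic twist families. For all curves of height at most $H$, Park, Poonen, Voight and Wood \cite{PPVW} showed conditionally that the average is $H^{1/12+o(1)}$. We know of no family of elliptic curves over $\Q$ for which an asymptotic formula appears in the literature.

We prove such a formula for the curves with $j$-invariant $0$. Each of these is isomorphic over $\Q$ to a unique {\it Mordell curve}
$$E_k:\ \ y^2=x^3+k,$$
where $k\neq 0$ is a sixth-power-free integer. For $j\in\{0,1\}$, we let
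$$\KK_j^{\pm}(X):=\{k \text{ sixth-power-free}\ :\ 0<\pm k\leq X \ \text{ and }\ \mathrm{ord}_{s=1}L(E_k,s)=j\}.$$
By theorems of Coates--Wiles and Rubin (see \cite{Rubin}), the condition $L(E_k,1)\neq 0$ holds exactly when $E_k(\Q)$ and $\Sh(E_k)$ are both finite. In this case Burungale and Flach \cite[Corollary 2]{BF} have proved the full Birch and Swinnerton-Dyer formula
\begin{equation}\label{BSD}
|\Sh(E_k)|=\frac{L(E_k,1)\cdot|E_k(\Q)_{\tor}|^2}{\Omega(E_k)\cdot \Tam(E_k)}.
\end{equation}
Here $\Omega(E_k)$ is the real period, and $\Tam(E_k)=\prod_p c_p$ is the product of the Tamagawa numbers.

To state our results, let $\omega:=e^{2\pi i/3}$, and let
$$\Omega_-:=\frac{\Gamma(1/3)^3}{2^{4/3}\pi}\ \ \ \text{ and }\ \ \ \Omega_+:=\sqrt3\,\Omega_-.$$
For $r\in\{3,6\}$ and primes $p\neq 3$, we define
\begin{equation}\label{zp}
z_r(p):=\begin{cases} \dfrac{p}{p+1} &\text{if } p\equiv 2 \pmod 3,\\[10pt]
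\dfrac{p}{p-1}\cdot\dfrac{p^r-1}{|\varpi^r-1|^2}\ \ &\text{if } p=|\varpi|^2, \text{ where } \varpi\in\Z[\omega] \text{ and } \varpi\equiv 1\pmod 3.\end{cases}
\end{equation}
Products over primes are always taken in increasing order.

\begin{theorem}\label{RankZero}
As $X\to+\infty$, we have
$$\sum_{k\in\KK_0^{\pm}(X)}|\Sh(E_k)|\ \sim\ \frac{6(\alpha\mp\beta)}{7\,\Omega_{\pm}}\cdot X^{7/6},$$
where $\alpha:=\prod_p\alpha_p$ and $\beta:=\prod_p\beta_p$ satisfy $0<\beta<\alpha$, and the rational numbers $\alpha_p$ and $\beta_p$ are given in Lemma~\ref{Densities}.
\end{theorem}

The analog of Siegel's theorem concerns curves of rank one. We write $\Reg(E)$ for the regulator, and $|\Sh(E)|_{\mathrm{an}}$ for the order of $\Sh(E)$ predicted by the Birch and Swinnerton-Dyer formula.

\begin{theorem}\label{RankOne}
As $X\to+\infty$, we have
$$\sum_{k\in\KK_1^{\pm}(X)}\Reg(E_k)\cdot|\Sh(E_k)|_{\mathrm{an}}\ \sim\ \frac{6(\alpha\pm\beta)}{7\,\Omega_{\pm}}\cdot X^{7/6}\log X.$$
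\end{theorem}

\begin{remark}
The main theorem of the recent preprint \cite{OpenAI} implies that $|\Sh(E_k)|_{\mathrm{an}}=|\Sh(E_k)|$ in Theorem~\ref{RankOne}. None of our proofs use that result.
\end{remark}

\begin{example}
We have $\alpha\approx 0.615$ and $\beta\approx 0.040$, which give the constants in Table~\ref{Constants}. In rank zero, the periods alone would make the ratio of the two constants $\sqrt3$. The term $\beta$, which comes from root numbers, raises it to about $1.97$.
\end{example}

\begin{table}[!ht]
\begin{tabular}{|c||c|c|}
\hline
 & $k>0$ & $k<0$\\ \hline
Theorem~\ref{RankZero} & $0.117$ & $0.231$\\ \hline
Theorem~\ref{RankOne} & $0.134$ & $0.203$\\ \hline
\end{tabular}
\smallskip
\caption{Approximate leading constants}\label{Constants}
\end{table}

These theorems rest on a mean value formula for central $L$-values. For quadratic twists, such formulas go back to Bump, Friedberg and Hoffstein \cite{BFH}, Murty and Murty \cite{MM}, and Iwaniec \cite{Iwaniec}. Twists of higher order by rational integers are harder, because $\Z$ is a thin subset of $\Z[\omega]$. The most studied case is that of the curves
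$$C_m:\ \ x^3+y^3=m,$$
whose central values for cube-free $m$ were investigated by Zagier and Kramarz \cite{ZK}. The heuristic of Goldfeld and Viola \cite{GV} predicts that their mean is obtained by averaging the Dirichlet coefficients. Lieman \cite{Lieman} obtained a weighted mean value using metaplectic forms (see also Diaconu and Tian \cite{DT}). We confirm the prediction for the unweighted mean.

\begin{theorem}\label{Cubic}
As $m$ runs over the positive cube-free integers, we have
$$\lim_{X\to+\infty}\frac{\sum_{m\leq X}L(C_m,1)}{\sum_{m\leq X}1}=\prod_{p\neq 3}\frac{p^2z_3(p)+p+1}{p^2+p+1}.$$
\end{theorem}

The proofs use three observations. First, a prime $p\geq 5$ which exactly divides $k$ has $c_p=1$. Therefore $\Tam(E_k)$ is governed by the square factors of $k$ and by congruences, and it can be averaged one prime at a time, as Griffin, Ono and Tsai \cite{GOT} did for all short Weierstrass curves. This fails for quadratic twists, and so our method does not apply to Delaunay's original conjecture. Second, a cubic or sextic character is nontrivial on squares. The sieve for square factors $a^2$ therefore contains an oscillating sum over $a$. This gain makes up for the loss in the large sieve inequality of Baier and Young \cite{BY}, who named the Mordell curves as a motivation for their work. Third, the remaining terms are sums of Gauss sums, and we only need to improve on their trivial bound by a factor tending to zero. We do not obtain a rate of convergence.

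In Section~\ref{Local} we compute the local densities. In Section~\ref{Characters} we estimate the required character sums. In Section~\ref{Proofs} we derive the mean value formula for $L$-values, and we prove Theorems~\ref{RankZero}, \ref{RankOne} and \ref{Cubic}.

\section{Local data for Mordell curves}\label{Local}

Let $k\neq0$ be sixth-power-free. For a prime $p$ we write $k=p^vu$, where $v=v_p(k)$. We let $\chi_{-3}$ and $\chi_{-4}$ be the nontrivial characters modulo $3$ and $4$.

\subsection{Tamagawa numbers, periods and root numbers}\label{LocalData}
The Kodaira types and Tamagawa numbers of $E_k$ are listed in the Appendix. They are the case $a_4=0$ of the classification by Tate's algorithm in \cite[Section 2]{GOT}. The equation $y^2=x^3+k$ is minimal unless $k\equiv 16\pmod{64}$. In that case the substitution $(x,y)\to(4x,8y+4)$ gives a minimal model with good reduction at $2$. For $\pm k>0$, it follows that
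\begin{equation}\label{Period}
\Omega(E_k)=\begin{cases}2\,\Omega_\pm|k|^{-1/6} &\text{if } k\equiv 16\pmod{64},\\ \ \Omega_\pm|k|^{-1/6}&\text{otherwise.}\end{cases}
\end{equation}
The Euler factor $L_2(E_k,s)$ is $(1+2^{1-2s})^{-1}$ in the first case, and is $1$ in the second. The reduction is additive at $3$. It is also additive at every $p\geq 5$ dividing $k$, with conductor exponent $2$.

The root number is $w(k)=-\prod_pw_p(k)$. For $p\geq5$, we have $w_p=1$ if $v=0$, $w_p=\chi_{-4}(p)$ if $v$ is odd, and $w_p=\chi_{-3}(p)$ if $v\in\{2,4\}$ (see \cite{Rohrlich}). We define
$$\sigma_2(k):=w_2(k)\chi_{-4}(k/2^{v_2(k)})\ \ \ \text{ and }\ \ \ \sigma_3(k):=(-1)^{v_3(k)}w_3(k).$$
For $p\geq5$, we let $\sigma_p(k):=\chi_{-3}(p)$ if $v\in\{2,4\}$, and $\sigma_p(k):=1$ otherwise. The product of $\chi_{-4}(p)$ over the primes $p\geq 5$ with $v_p(k)$ odd is $\sgn(k)\chi_{-4}(k/2^{v_2(k)})(-1)^{v_3(k)}$. Therefore, we have
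\begin{equation}\label{Sign}
w(k)=-\sgn(k)\prod_p\sigma_p(k).
\end{equation}
The formulas for $w_2$ and $w_3$ in \cite{Liverance} (see also \cite[Section 4]{VA}) give the values of $\sigma_2$ and $\sigma_3$ in the Appendix.

\subsection{Local densities}
We define locally constant functions $\phi_p$ on $\Z_p$ by
$$\phi_p(k):=\begin{cases}0&\text{if } p^6\mid k,\\ z_6(p)&\text{if } p\geq5 \text{ and } p\nmid k,\\ 1/3&\text{if } p=2\text{ and }k\equiv16\pmod{64},\\ 1/c_p(E_k)\ \ &\text{otherwise.}\end{cases}$$
Using the Haar probability measure, we let $\alpha_p:=\int_{\Z_p}\phi_p$ and $\beta_p:=\int_{\Z_p}\sigma_p\phi_p$.

\begin{lemma}\label{Densities}
The following are true.
\begin{enumerate}
\item We have $\alpha_2=155/192$ and $\beta_2=25/64$.
\item We have $\alpha_3=620/729$ and $\beta_3=10/81$.
\item If $p\geq5$ and $\chi:=\chi_{-3}(p)$, then
\begin{align*}
\alpha_p&=\Big(1-\frac1p\Big)\Big(z_6(p)+\frac1p+\frac{2}{3p^2}+\frac{5+\chi}{8p^3}+\frac{2}{3p^4}+\frac1{p^5}\Big),\\
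\beta_p&=\Big(1-\frac1p\Big)\Big(z_6(p)+\frac1p+\frac{2\chi}{3p^2}+\frac{5+\chi}{8p^3}+\frac{2\chi}{3p^4}+\frac1{p^5}\Big).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
The set $p^v\Z_p^\times$ has measure $(1-1/p)p^{-v}$. For $v=0,\dots,5$, the tables in the Appendix give the following averages over $u$:
$$\begin{array}{llll}
\phi_2: & \frac56,\ 1,\ \frac7{12},\ \frac12,\ \frac23,\ 1,\qquad\qquad & \sigma_2\phi_2: & \frac16,\ 1,\ -\frac1{12},\ \frac12,\ \frac23,\ 1,\\[4pt]
\phi_3: & \frac56,\ 1,\ \frac23,\ \frac{11}{18},\ \frac23,\ 1, & \sigma_3\phi_3: & \frac16,\ 0,\ \frac13,\ -\frac7{18},\ -\frac13,\ 0.
\end{array}$$
This proves (1) and (2). Suppose that $p\geq5$. If $v\in\{1,5\}$, then $c_p=1$. If $v\in\{2,4\}$, then $c_p$ is $1$ or $3$ with equal probability. If $v=3$ and $\chi=-1$, then $c_p=2$. If $v=3$ and $\chi=1$, then $c_p=4$ with probability $1/3$, and $c_p=1$ otherwise. This proves (3).
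\end{proof}

Each of $z_r(p)$, $\alpha_p$ and $\beta_p$ is positive and equals $1+\chi_{-3}(p)/p+O(p^{-3/2})$. Their products therefore converge to positive limits, and we have $\beta<\alpha$. The next lemma passes from local to global averages.

\begin{lemma}\label{Mean}
Suppose that the functions $f_p:\Z_p\to\R$ are locally constant, and that there is a constant $C$ for which
$|f_p(k)-1|\leq C(p^{-1}\one_{p\mid k}+\one_{p^2\mid k})$
for all primes $p>p_0$. Then we have
$$\lim_{X\to+\infty}\frac1X\sum_{0<\pm k\leq X}\ \prod_pf_p(k)=\prod_p\int_{\Z_p}f_p.$$
\end{lemma}

\begin{proof}
We expand $\prod_{p>p_0}f_p=\sum_qh_q$, where $q$ is a product of distinct primes $p>p_0$ and $h_q:=\prod_{p\mid q}(f_p-1)$. For every $X$, we have $\sum_{0<\pm k\leq X}|h_q(k)|\leq X\prod_{p\mid q}2Cp^{-2}$, and this bound is summable over $q$. Hence we may take the limit term by term. Each function $h_q\prod_{p\leq p_0}f_p$ is periodic, and the Chinese Remainder Theorem gives its mean.
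\end{proof}

We apply the lemma to $\phi_p$ and to $\sigma_p\phi_p$, after dividing by $z_6(p)$ when $p\geq5$. Using (\ref{Sign}), for $j\in\{0,1\}$ we obtain
\begin{equation}\label{ModelMean}
\lim_{X\to+\infty}\frac1X\sum_{0<\pm k\leq X}\big(1+(-1)^jw(k)\big)\prod_p\phi_p(k)=\alpha\mp(-1)^j\beta.
\end{equation}

\section{Sums of cubic and sextic characters}\label{Characters}

Let $\NN$ be the set of $n\in\Z[\omega]$ which are coprime to $2$ and satisfy $n\equiv1\pmod3$. Every ideal coprime to $6$ has a unique generator in $\NN$. For $n\in\NN$ and $x\in\Z$, we use the Jacobi and cubic residue symbols to define
$$\chi_n(x):=\leg{x}{|n|^2}\leg{x}{n}_3\ \ \ \text{ and }\ \ \ \psi_x(n):=\chi_n(4x)\frac{n}{|n|}.$$
Thus $\chi_n(x)$ is the complex conjugate of the sextic residue symbol, and it is multiplicative in both variables. For fixed $x\neq0$ it is periodic in $n$. For fixed $n$ it is a Dirichlet character modulo $\rad(|n|^2)$, which is principal if $n\in\Z$. If $|\varpi|^2=p$ is prime, then $\chi_\varpi$ and $\chi_{\overline\varpi}$ are the two characters of order $6$ modulo $p$.

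From now on we fix $t\in\{1,2\}$, corresponding to sextic and cubic twists, and we let
$$r:=6/t\ \ \ \text{ and }\ \ \ \eta_n:=\chi_n^t.$$
Let $\PP$ be the set of $n\in\NN$ for which $\eta_n$ is principal. Its elements are uniquely of the form
\begin{equation}\label{Principal}
n=\ell m^r,\ \ \text{ where } \ell\in\NN\cap\Z, \text{ and } m\in\NN \text{ has no rational prime divisor.}
\end{equation}
In particular, $\PP$ has $O(N^{1/2})$ elements with $|n|^2\leq N$.

We often factor $n\in\NN$ as $n=n_1n_2$, where $|n_1|^2$ is squarefree, $|n_2|^2$ is squarefull, and these norms are coprime. There are $O(Y^{1/2+\eps})$ possible $n_2$ with $|n_2|^2\leq Y$. For each $i\in\{1,2,4\}$, the characters $\chi_{n_1}^i$ are distinct, and $\chi_{n_1}^i$ is primitive of conductor $|n_1|^2$.

A {\it test function} is a smooth compactly supported function on $(0,\infty)$ or on $(0,\infty)^2$. Implied constants may depend on the supports of test functions and on bounds for their derivatives. They may also depend on $\eps>0$, which can change from line to line.

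\subsection{Mean square estimates}

\begin{lemma}\label{PV}
If $F$ is a test function, $N>0$, and $x$ is a nonzero integer, then
$$\sum_{n\in\NN}\psi_x(n)F(|n|^2/N)\ll\rad(x)^{1+\eps}.$$
The same bound holds with $\chi_n(x)$ in place of $\psi_x(n)$ if $x>0$ is not a sixth power.
\end{lemma}

\begin{proof}
We may assume that $N\gg1$. In both cases we are summing a nontrivial Hecke character of $\Q(\omega)$ whose conductor has norm $O(\rad(x)^2)$, and whose $L$-function is entire. On the line $\mathrm{Re}(s)=-\eps$, the functional equation bounds this $L$-function, with the Euler factors dividing $6x$ removed, by $O(\rad(x)^{1+O(\eps)}(1+|s|)^2)$. We apply Mellin inversion and move the contour to this line.
\end{proof}

We use the large sieve inequality of Baier and Young \cite[Theorems 1.4 and 1.5]{BY}. If the $\gamma_m$ are supported on squarefree $m\leq Y$ coprime to $6$, then it gives
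$$\sum_{q\leq Q}\ \sum_{\substack{\chi \bmod q\ \text{primitive}\\ \chi^6=\chi_0}}\Big|\sum_m\gamma_m\chi(m)\Big|^2\ll(QY)^\eps\,\Delta\sum_m|\gamma_m|^2,$$
where $\Delta:=\min\{Q^{11/9}+Q^{2/3}Y,\ Q+Q^{1/3}Y^{5/3}+Y^{12/5}\}$. Taking the first entry if $Q\leq Y^2$, and the second entry otherwise, we find that
\begin{equation}\label{BYbound}
\Delta\ll Q+Q^{1/2}Y^{13/9}.
\end{equation}

\begin{lemma}\label{Sieve}
If $i\in\{1,2,4\}$, $N,Y\geq1$, and $|\gamma_m|\leq1$, then
$$\sum_{n\in\NN,\ |n|^2\leq N}\Big|\sum_{m\leq Y}\gamma_m\chi_n(m)^i\Big|^2\ll Y^{1+\eps}\big(N+N^{1/2}Y^{13/9}\big).$$
\end{lemma}

\begin{proof}
First suppose that $N\leq 2Y^3$, so that $N^\eps\ll Y^{3\eps}$. We write $m=m_0m'$, where $m'$ is squarefree and coprime to $6$, and $m_0$ is a square times a divisor of $6$. We have $\sum_{m_0\leq Y}m_0^{-1/2}\ll Y^\eps$. By Minkowski's inequality over $m_0$ and (\ref{BYbound}), the $n$ with a given $n_2$ contribute
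$$\ll Y^{1+\eps}\big(N|n_2|^{-2}+N^{1/2}|n_2|^{-1}Y^{13/9}\big).$$
Summing over $n_2$ gives the claim in this case.

It remains to treat the range $Y^3<|n|^2\leq N$. We cover it by dyadic ranges $|n|^2\asymp N'$, majorize each by a test function, and expand the square. The pair $(m_1,m_2)$ leads to a sum of $\chi_n(x)$ with $x=(m_1m_2^5)^i$. If $x$ is a sixth power, then $m_1/m_2$ is a cube. There are $O(Y)$ such pairs, and each contributes $O(N')$. By Lemma~\ref{PV}, every other pair contributes $O(Y^{2+\eps})$. The total is $O(YN'+Y^{4+\eps})=O(Y^{1+\eps}N')$, and we sum over $N'$.
\end{proof}

It is important that the last lemma loses no factor $N^\eps$. The same is true of the next one.

\begin{lemma}\label{Smooth}
Let $\xi$ be a primitive character modulo $M$, and let $F$ be a test function whose derivatives of order at most $3$ are bounded by $1$. If $N\geq1$, $B>0$ and $K:=N/B$, then
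$$\sum_{\substack{n\in\NN\setminus\PP,\ |n|^2\leq N\\ (n,M)=1}}\Big|\sum_b\xi(b)\eta_n(b)F(b/B)\Big|^2\ll B(1+K)^\eps\big(N+N^{1/2}K^{13/9}\big).$$
The implied constant depends only on $M$, $\eps$ and the support of $F$.
\end{lemma}

\begin{proof}
We fix $n_2$. Then $\xi(b)\eta_{n_2}(b)=\xi^*(b)\one_{(b,f)=1}$, where $\xi^*$ is primitive of conductor $q^*$, and $fq^*=M\rad(|n_2|^2)$. The character $\vartheta:=\xi^*\eta_{n_1}$ is primitive of conductor $q:=q^*|n_1|^2$, and $q>1$ because $n\notin\PP$. M\"obius inversion and Poisson summation give
\begin{equation}\label{Poisson}
\sum_b\xi(b)\eta_n(b)F\Big(\frac bB\Big)=\sum_{\ell\mid f}\mu(\ell)\vartheta(\ell)\frac{B\,\tau(\vartheta)}{\ell q}\sum_{h\neq0}\overline\vartheta(h)\widehat F\Big(\frac{hB}{\ell q}\Big),
\end{equation}
where $\tau(\vartheta)$ is the Gauss sum and $\widehat F$ is the Fourier transform.

Let $H:=\ell q/B$, so that $H\leq MK$, and let $S(y):=\sum_{1\leq h\leq y}\vartheta(h)$. The factor in front of the sum over $h$ is at most $B^{1/2}H^{-1/2}$ in absolute value. We have $\widehat F'(y)\ll(1+|y|)^{-3}$ and
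$$H^{-3/2}(1+y/H)^{-3}\ll_M y^{-3/2}(1+y/K)^{-1}.$$
Therefore, partial summation shows that (\ref{Poisson}) is
\begin{equation}\label{Integral}
\ll|n_2|^\eps B^{1/2}\int_1^\infty\frac{|S(y)|}{y^{3/2}(1+y/K)}\,dy.
\end{equation}
By Minkowski's inequality and Lemma~\ref{Sieve}, the sum over $n_1$ of the square of (\ref{Integral}) is
$$\ll|n_2|^\eps B(1+K)^\eps\big(N|n_2|^{-2}+N^{1/2}|n_2|^{-1}K^{13/9}\big).$$
Summing over $n_2$ gives $O(B(1+K)^\eps(N+N^{1/2+\eps}K^{13/9}))$. If $K\geq N^{1/4}$, then $N^\eps\leq K^{4\eps}$. Otherwise, we have $N^{1/2+\eps}K^{13/9}\leq N$. The lemma follows in either case.
\end{proof}

\subsection{Gauss sums}
For $n\in\Z[\omega]$, we let $\theta(n):=\tau(\eta_n)/|n|$ if $n\in\NN$ has squarefree norm, and $\theta(n):=0$ otherwise. The next lemma combines the twisted multiplicativity of Gauss sums, as exploited by Heath-Brown and Patterson \cite{HBP}, with the argument of Daboussi and K\'atai \cite{Katai}.

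\begin{lemma}\label{Gauss}
Let $P$ be a periodic function on $\Z[\omega]$, and let $G$ be a smooth compactly supported function on $\C^\times$. As $N\to+\infty$, we have
$$\Sigma:=\sum_n\theta(n)P(n)G(n/\sqrt N)=o(N).$$
\end{lemma}

\begin{proof}
Suppose that $\varpi\in\NN$ has prime norm $p\equiv1\pmod{12}$. If $n\in\NN$ has squarefree norm coprime to $p$, then
$\tau(\eta_{\varpi n})=\eta_\varpi(|n|^2)\eta_n(p)\tau(\eta_\varpi)\tau(\eta_n)$. The Jacobi symbols in $\chi_\varpi(|n|^2)\chi_n(p)$ cancel by quadratic reciprocity. By cubic reciprocity, what remains is
$$\leg{n\overline n}{\varpi}_3\leg{\varpi\overline\varpi}{n}_3=\leg{n}{\varpi}_3^2\leg{\overline n}{\varpi}_3\leg{n}{\overline\varpi}_3=\leg{n}{\varpi}_3^2.$$
Hence, for every $n\in\Z[\omega]$ we have
\begin{equation}\label{Twisted}
\theta(\varpi n)=\theta(\varpi)\theta(n)\leg n\varpi_3^{2t}\one_{\overline\varpi\,\nmid\, n}.
\end{equation}

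We fix a finite set of such $\varpi$, with distinct norms coprime to the period of $P$. The sum $J:=\sum|\varpi|^{-2}$ can be made as large as we like. Let $\nu(n)$ be the number of these $\varpi$ which divide $n$, and let $f(n):=P(n)G(n/\sqrt N)$. For large $N$, the Chinese Remainder Theorem gives $\sum_{|n|^2\ll N}(\nu(n)-J)^2\ll JN$. Therefore, we have
$$J\Sigma=\sum_n\sum_\varpi\theta(\varpi n)f(\varpi n)+O(J^{1/2}N).$$
By (\ref{Twisted}) and Cauchy--Schwarz, the square of the double sum is
$$\ll N\sum_{n\in\Z[\omega]}\Big|\sum_\varpi\theta(\varpi)\leg n\varpi_3^{2t}\one_{\overline\varpi\,\nmid\, n}\,f(\varpi n)\Big|^2.$$
We expand the square. The diagonal terms contribute $O(JN)$ to the sum over $n$. A term with $\varpi\neq\varpi'$ is a smooth function of $n/\sqrt N$ times a periodic function of $n$. This periodic function has mean zero, because $\leg{\cdot}{\varpi}_3^{2t}$ is nonprincipal and the other factors have periods coprime to $\varpi$. Such a term therefore contributes $o(N)$. We conclude that $\limsup|\Sigma|/N\ll J^{-1/2}$, with an implied constant depending only on $P$ and $G$.
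\end{proof}

\subsection{A trilinear sum}
Let $x\neq0$ be an integer, let $R:=\rad(6x)$, and let $\xi$ be a primitive character whose conductor $M$ divides a power of $R$. Given a test function $\Phi$, coefficients $|\gamma_a|\leq1$, and parameters $A\geq1$ and $B,N>0$, we define
$$T:=\frac1{\sqrt N}\sum_{A\leq a<2A}\gamma_a\sum_b\xi(b)\sum_{n\in\NN\setminus\PP}\psi_x(n)\,\eta_n(a^2b)\,\Phi\Big(\frac{a^2b}{A^2B},\frac{|n|^2}N\Big).$$
Only those $n$ coprime to $M$ contribute, since $\psi_x(n)=0$ for the others.

\begin{lemma}\label{Trilinear}
The following are true.
\begin{enumerate}
\item If $\lambda:=N/(RA^2B)$, then $T\ll_M A^2B\cdot R^{5/6}A^{-1/30}(\lambda^{1/9}+\lambda)$.
\item If $x,\xi,\Phi,A$ and $N/B$ are fixed, then $T=o(B)$ as $B\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $B,N\gg1$, as otherwise $T=0$. Let $K:=N/B$.

To prove (1), we first separate $a$ from $b$. We insert a redundant test function of $b/B$, and we apply Mellin inversion to the first variable of $\Phi$. The Mellin transform decays rapidly, uniformly in the second variable. We then apply Cauchy--Schwarz to the sum over $n$. Lemma~\ref{Sieve} with $i=2t$ applies to the sum over $a$, and Lemma~\ref{Smooth} applies to the sum over $b$. We obtain
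$$T\ll(A(1+K))^\eps\Big(\frac{AB}{N}\Big)^{1/2}\big(N^{1/2}+N^{1/4}A^{13/18}\big)\big(N^{1/2}+N^{1/4}K^{13/18}\big).$$
Since $N=BK$, this reads
\begin{equation}\label{First}
T\ll(A(1+K))^\eps(1+\kappa)(T_1+T_2),
\end{equation}
where
$$T_1:=BA^{1/2}K^{1/2},\qquad T_2:=B^{3/4}A^{11/9}K^{1/4},\qquad \kappa:=K^{17/36}B^{-1/4}.$$

If $\kappa>1$, then $1\ll B\ll K^2$, and we require a second bound. We restore the terms $n\in\PP$ at a cost of $O(AB)$. For each $a$ and $b$, we apply Lemma~\ref{PV} to the integer $x(a^2b)^t$, whose radical is $O(RAB)$. This gives
\begin{equation}\label{Second}
T\ll AB+(RAK)^\eps T_3,\ \ \text{ where }\ \ T_3:=RA^2B^{3/2}K^{-1/2}.
\end{equation}
In this range we have $AB\ll BA^{11/9}K^{1/4}$, and
\begin{align*}
\min(\kappa T_1,T_3)&\leq(\kappa T_1)^{2/3}T_3^{1/3}=BR^{1/3}AK^{13/27},\\
\min(\kappa T_2,T_3)&\leq(\kappa T_2)^{1/2}T_3^{1/2}=BR^{1/2}A^{29/18}K^{1/9}.
\end{align*}
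For every value of $\kappa$, it follows from (\ref{First}) and (\ref{Second}) that
$$T\ll(RA(1+K))^\eps B\big(A^{1/2}K^{1/2}+A^{11/9}K^{1/4}+R^{1/3}AK^{13/27}+R^{1/2}A^{29/18}K^{1/9}\big).$$
Substituting $K=\lambda RA^2$, we find that
$$\frac T{A^2B}\ll(RA(1+\lambda))^\eps\Big(\frac{(\lambda R)^{1/2}}{A^{1/2}}+\frac{(\lambda R)^{1/4}}{A^{5/18}}+\frac{\lambda^{13/27}R^{22/27}}{A^{1/27}}+\frac{\lambda^{1/9}R^{11/18}}{A^{1/6}}\Big).$$
This proves (1).

To prove (2), we may fix $a$. We evaluate the sum over $b$ by (\ref{Poisson}), with $F(y)=\Phi(a^2y/A^2,|n|^2/N)$. Since $K$ is fixed and $|S(y)|\leq y$, the bound (\ref{Integral}) shows that this sum is $O(|n_2|^\eps B^{1/2})$. The $n$ with $|n_2|^2>Y$ therefore contribute $O(BY^{-1/3})$ to $T$, and so we may fix $n_2$ and $\ell$. For large $N$ we then have $q\asymp N$, and the condition $n\notin\PP$ is automatic. The terms with a given $h$ contribute $O(Bh^{-2})$, and so we may also fix $h$. Finally, we have
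$$\tau(\vartheta)=\xi^*(|n_1|^2)\,\eta_{n_1}(q^*)\,\tau(\xi^*)\,|n_1|\,\theta(n_1).$$
Apart from $\theta(n_1)$, every remaining factor is either a periodic function of $n_1$ (the characters and the coprimality conditions), or a fixed smooth function of $n_1/\sqrt N$ (the weights and $n_1/|n_1|$). Lemma~\ref{Gauss} shows that the sum over $n_1$ is $o(N)=o(B)$.
\end{proof}

\section{Proofs}\label{Proofs}

\subsection{Mean values of central $L$-values}
Let $k_0\neq0$ be sixth-power-free. If $t=2$, then we also assume that $-3k_0$ is a square. We let $R:=\rad(6k_0)$, and we let $\DD$ be the set of positive squarefree integers coprime to $R$. We study the curves $E_k$ with
$$k=k_0d^t,\qquad d\in\DD.$$
The isomorphism classes of $E_k$ over $\Q_2$ and $\Q_3$ depend only on $k_0$ and $d$ modulo $72$. Section~\ref{LocalData} therefore gives the following facts.
\begin{itemize}
\item The conductor of $E_k$ is $(\delta Rd)^2$, where $\delta$ lies in a fixed finite set of positive numbers.
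\item The quantities $\delta$, $L_2(E_k,s)$ and $w(k)$ depend only on $k_0$ and $d$ modulo $72$. Indeed, $\prod_{p\mid d}w_p(k)$ is $\chi_{-4}(d)$ if $t=1$, and is $\chi_{-3}(d)$ if $t=2$.
\item If $t=1$, then $\Tam(E_k)$ and $|k|^{1/6}\Omega(E_k)$ depend only on $k_0$ and $d$ modulo $72R$.
\end{itemize}
For $j\in\{0,1\}$, we let $\DD_j:=\{d\in\DD: w(k_0d^t)=(-1)^j\}$. For $d\in\DD_j$ we have $L^{(j)}(E_k,1)\geq0$. For $j=0$ this is contained in (\ref{BSD}), and for $j=1$ it is a standard consequence of the Gross--Zagier formula \cite{GZ}. We define
\begin{equation}\label{Model}
\mm(k):=L_2(E_k,1)\prod_{p\,\nmid\,6k}z_r(p).
\end{equation}

\begin{theorem}\label{Moment}
If $j\in\{0,1\}$, then the following are true.
\begin{enumerate}
\item Uniformly in $k_0$ and $D\geq1$, we have
$$\sum_{d\in\DD_j,\ d\leq D}L^{(j)}(E_{k_0d^t},1)\ll R^{9/10}D(\log RD)^j\ \ \ \text{ and }\ \ \ \sum_{d\in\DD,\ d\leq D}\mm(k_0d^t)\ll R^{\eps}D.$$
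\item Fix $k_0$, a real number $\gamma\geq0$, and a function $f$ of period $72R$. As $D\to+\infty$, we have
$$\sum_{d\in\DD_j,\ d\leq D}f(d)\Big(\frac dD\Big)^{\gamma}\Big(L^{(j)}(E_{k_0d^t},1)-2\,\mm(k_0d^t)(\log D)^j\Big)=o\big(D(\log D)^j\big).$$
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Chapter 18]{IR}, we have
$$L(E_k,1+s)=L_2(E_k,1+s)\sum_{n\in\NN}\psi_k(n)|n|^{-1-2s}.$$
For $d\in\DD_j$, the functional equation gives
\begin{equation}\label{AFE}
L^{(j)}(E_k,1)=2\sum_{n\in\NN}\frac{\psi_{k_0}(n)\eta_n(d)}{|n|}V\Big(\frac{|n|^2}{Rd}\Big),
\end{equation}
where
$$V(y):=\frac1{2\pi i}\int_{(1)}L_2(E_k,1+s)\Gamma(1+s)\Big(\frac{\delta}{2\pi y}\Big)^s\frac{ds}{s^{j+1}}.$$
The function $V$ belongs to a fixed finite set, and it is determined by $k_0$ and $d$ modulo $72$. Moving the contour to $\mathrm{Re}(s)=1/20$ or $\mathrm{Re}(s)=2$ shows that
\begin{equation}\label{Vbound}
y^lV^{(l)}(y)\ll_l\min(y^{-1/20},y^{-2}).
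\end{equation}

\smallskip\noindent{\bf Step 1} (The terms $n\in\PP$). By (\ref{Principal}), we have
$$Z(s):=\sum_{n\in\PP}\frac{\psi_k(n)}{|n|^{1+2s}}=\sum_{\substack{\ell\geq1\\ (\ell,2k)=1}}\frac{\chi_{-3}(\ell)}{\ell^{1+2s}}\cdot\sum_m\frac{\psi_k(m)^r}{|m|^{r(1+2s)}},$$
where $m\in\NN$ has no rational prime divisor. For $\mathrm{Re}(s)\geq-1/10$, the sum over $m$ converges absolutely. In this region $Z(s)$ is therefore holomorphic, and
$$Z(s)\ll(1+|s|)g(k),\ \ \text{ where }\ \ g(k):=\prod_{p\mid k}(1+p^{-4/5}).$$

At an inert prime $p\nmid6k$, the Euler factor of $Z(0)$ is $p/(p+1)$. At a split prime $p=|\varpi|^2$ not dividing $6k$, it is
$$\frac p{p-1}\cdot\frac{1-|\zeta|^2}{|1-\zeta|^2},\ \ \text{ where }\ \ \zeta:=\chi_\varpi(4k)^r\,\overline\varpi^{\,-r}.$$
We have $\chi_\varpi(4k)^r=1$. This is clear for $r=6$, and for $r=3$ it holds because $\leg kp=\leg{-3}p=1$. In all cases the Euler factor is $z_r(p)$, and so $\mm(k)=L_2(E_k,1)Z(0)$. In particular, we have $0<\mm(k)\ll g(k)$.

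We insert the definition of $V$ and move the contour to $\mathrm{Re}(s)=-1/10$, passing only the pole at $s=0$. The terms $n\in\PP$ of (\ref{AFE}) thus contribute
\begin{equation}\label{MainTerm}
2\,\mm(k)(\log Rd)^j+O\big(g(k)(Rd)^{(j-1)/10}\big).
\end{equation}
We note that $g(k_0d^t)\ll R^\eps g(d)$ and $\sum_{d\leq D}g(d)^2\ll D$. This proves the second bound in (1).

\smallskip\noindent{\bf Step 2} (The terms $n\notin\PP$). Let $W$ be a test function, let $V$ be one of the functions above, and let $\xi$ be a primitive character of conductor $M\mid 72R$. We consider
$$\mathcal E(D):=\sum_{d\in\DD}\xi(d)W\Big(\frac dD\Big)\sum_{n\in\NN\setminus\PP}\frac{\psi_{k_0}(n)\eta_n(d)}{|n|}V\Big(\frac{|n|^2}{Rd}\Big).$$
We claim that
\begin{equation}\label{Error}
\mathcal E(D)\ll_MR^{9/10}D,\ \ \text{ and that }\ \ \mathcal E(D)=o(D)\ \text{ for fixed } k_0.
\end{equation}

We use the identity
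$$\one_{\DD}(d)=\sum_{\substack{ea^2b=d\\ e\mid R,\ (a,R)=1}}\mu(e)\mu(a),$$
and we split $a$ into the ranges $A\leq a<2A$, where $A=1,2,4,\dots$. We choose a test function $U$ with $\sum_{\rho\in2^{\Z}}U(y/\rho)=1$, and we insert this partition of unity at $y=|n|^2/(RD)$. The piece indexed by $(e,A,\rho)$ is $\mu(e)\xi(e)\min(\rho^{-1/20},\rho^{-2})\,T$, where $T$ is the sum in Lemma~\ref{Trilinear} with
$$x=k_0e^t,\qquad B=\frac D{eA^2},\qquad N=\rho RD,\qquad \Phi(u,v)=\frac{W(u)U(v)V(\rho v/u)}{\sqrt v\,\min(\rho^{-1/20},\rho^{-2})},$$
and $\gamma_a=\mu(a)\xi(a)^2\one_{(a,R)=1}$. By (\ref{Vbound}), the derivatives of $\Phi$ are bounded uniformly in $\rho$. We have $A^2B=D/e$ and $\lambda=e\rho$. By Lemma~\ref{Trilinear}~(1), this piece is
$$\ll_M DR^{5/6}A^{-1/30}(\rho^{1/9}+\rho)\min(\rho^{-1/20},\rho^{-2}).$$
This bound is summable over $A$ and $\rho$, and there are $O(R^\eps)$ values of $e$. The first claim in (\ref{Error}) follows. For fixed $k_0$, each piece is $o(D)$ by Lemma~\ref{Trilinear}~(2), and so the second claim follows by dominated convergence.

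\smallskip\noindent{\bf Step 3} (Conclusion). To prove (1), we split $\DD_j$ into classes modulo $72$, which we detect with characters. On $\DD$, each of these characters agrees with a primitive character of conductor $M\mid72$. Therefore, (\ref{MainTerm}) and (\ref{Error}) give
$$\sum_{d\in\DD_j}W(d/D)L^{(j)}(E_k,1)\ll R^{9/10}D(\log RD)^j$$
uniformly in $k_0$. Since the $L$-values are nonnegative, (1) follows by summing over dyadic ranges.

To prove (2), we may restrict $d$ to a single class modulo $72R$. We detect this class with characters, and we use (\ref{MainTerm}) and the second claim in (\ref{Error}). For every test function $W$, we obtain
\begin{equation}\label{Smoothed}
\sum_dW(d/D)\big(L^{(j)}(E_k,1)-2\,\mm(k)(\log D)^j\big)=o\big(D(\log D)^j\big).
\end{equation}
Given a small $\eps>0$, we choose $0\leq W\leq1$ supported in $(0,1)$ with $W(y)=y^\gamma$ on $[\eps,1-\eps]$. By (1), the terms with $d\leq\eps D$ contribute $O(\eps D(\log D)^j)$. By Cauchy--Schwarz, the sum of $\mm(k)$ over $|d-D|\leq2\eps D$ is $O(\eps^{1/2}D)$. Nonnegativity and (\ref{Smoothed}), applied to a majorant of the interval $[1-\eps,1]$, then show for large $D$ that the terms with $(1-\eps)D\leq d\leq D$ contribute $O(\eps^{1/2}D(\log D)^j)$. Letting $\eps\to0$ gives (2).
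\end{proof}

\subsection{Proof of Theorems~\ref{RankZero} and \ref{RankOne}}
We take $t=1$. By (\ref{BSD}) for $j=0$, and by definition for $j=1$, the sums in the two theorems are
\begin{equation}\label{Target}
\sum_{\substack{0<\pm k\leq X\\ w(k)=(-1)^j}}\frac{L^{(j)}(E_k,1)\cdot|E_k(\Q)_{\tor}|^2}{\Omega(E_k)\Tam(E_k)},
\end{equation}
where $k$ is sixth-power-free. The torsion subgroup has order at most $6$, and it is trivial unless $k$ is a square, a cube, or $-432$. There are $O(X^{1/2})$ such $k$. Their conductors are $O(X)$, and so the convexity bound gives $L^{(j)}(E_k,1)\ll X^{1/4+\eps}$. Hence we may drop the torsion factor from (\ref{Target}) at a cost of $O(X^{11/12+\eps})$.

We write $k=k_0d$, where $d$ is the product of the primes $p\geq5$ which exactly divide $k$. Every prime $p\geq5$ dividing $k_0$ then satisfies $p^2\mid k_0$. Therefore, we have
\begin{equation}\label{Tail}
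\sum_{k_0}\frac{\rad(6k_0)^{9/10}}{|k_0|}<\infty.
\end{equation}
For each $k_0$, we apply Theorem~\ref{Moment}~(2) with $D=X/|k_0|$, with $\gamma=1/6$, and with the periodic function
$$f(d)=\big(|k|^{1/6}\Omega(E_k)\Tam(E_k)\big)^{-1}.$$
This function is bounded uniformly in $k_0$. By Theorem~\ref{Moment}~(1) and (\ref{Tail}), dominated convergence allows us to sum the results over $k_0$. Hence (\ref{Target}) equals
$$(\log X)^j\sum_{0<\pm k\leq X}\frac{\big(1+(-1)^jw(k)\big)\mm(k)}{\Omega(E_k)\Tam(E_k)}+o\big(X^{7/6}(\log X)^j\big).$$
If $k\equiv16\pmod{64}$, then $L_2(E_k,1)=2/3$ and $c_2=1$. Therefore, (\ref{Period}) and (\ref{Model}) show in all cases that
$$\frac{\mm(k)}{\Omega(E_k)\Tam(E_k)}=\frac{|k|^{1/6}}{\Omega_\pm}\prod_p\phi_p(k).$$
Both theorems now follow from (\ref{ModelMean}) by partial summation. \qed

\subsection{Proof of Theorem~\ref{Cubic}}
We take $t=2$ and $j=0$. We write $m=m_0d$, where $d$ is the product of the primes $p\geq5$ which exactly divide $m$. The curve $C_m$ is isomorphic to $E_k$ with $k=k_0d^2$, where $k_0$ is the sixth-power-free part of $-432m_0^2$. We have $k\equiv16\pmod{64}$ exactly when $m$ is odd. Since $z_3(2)=2/3$, it follows that
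$$\mm(k)=\prod_{p\,\nmid\,3m}z_3(p).$$
The series $\sum_{m_0}\rad(6m_0)^{9/10}/m_0$ converges. Arguing as in the previous subsection, we find from Theorem~\ref{Moment} that
$$\sum_{m\leq X}L(C_m,1)=\sum_{m\leq X}(1+w(k))\,\mm(k)+o(X).$$

For fixed $m_0$, the root number $w(k_0d^2)$ is $\chi_{-3}(d)$ times a function of $d^2$ modulo $9$, because $d^2\equiv1\pmod 8$. It is thus an odd function of $d$ modulo $9$. When we apply Lemma~\ref{Mean} in the variable $d$ to $\one_{\DD}(d)w(k)\mm(k)$, the integral at $p=3$ vanishes. By dominated convergence over $m_0$, we obtain $\sum_{m\leq X}w(k)\mm(k)=o(X)$.

Finally, Lemma~\ref{Mean} shows that the mean of $\mm(k)$ over the cube-free $m$ is
$$\prod_{p\neq3}\frac{(1-p^{-1})\big(z_3(p)+p^{-1}+p^{-2}\big)}{1-p^{-3}}=\prod_{p\neq3}\frac{p^2z_3(p)+p+1}{p^2+p+1}.$$
This completes the proof. \qed

\section{Appendix}

The tables give the local data of $E_k$ at $p$, where $k=p^vu$ and $p\nmid u$.

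\renewcommand{\arraystretch}{1.25}
\begin{table}[!ht]
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
$v$ & $0$ & $1$ & $2$ & $3$ & $4$ & $5$\\ \hline
Type & $I_0$ & $II$ & $IV$ & $I_0^*$ & $IV^*$ & $II^*$\\ \hline
$c_p$ & $1$ & $1$ & $2+\leg up$ & $1+\#\{x\in\mathbb F_p: x^3=-u\}$ & $2+\leg up$ & $1$\\ \hline
$\sigma_p$ & $1$ & $1$ & $\chi_{-3}(p)$ & $1$ & $\chi_{-3}(p)$ & $1$\\ \hline
\end{tabular}
\smallskip
\caption{Local data for $p\geq5$}
\end{table}

\begin{table}[!ht]
\small
\begin{tabular}[t]{|c|c|c|c|c|}
\hline
$v$ & $u\bmod 8$ & Type & $c_2$ & $\sigma_2$\\ \hline\hline
$0$ & $1$ & $IV$ & $3$ & $-1$\\
$0$ & $5$ & $IV$ & $1$ & $-1$\\
$0$ & $3,7$ & $II$ & $1$ & $1$\\ \hline
$1$ & all & $II$ & $1$ & $1$\\ \hline
$2$ & $1$ & $IV^*$ & $3$ & $-1$\\
$2$ & $5$ & $IV^*$ & $1$ & $-1$\\
$2$ & $3,7$ & $I_0^*$ & $2$ & $1$\\ \hline
$3$ & all & $I_0^*$ & $2$ & $1$\\ \hline
$4$ & $1,5$ & $I_0$ & $1$ & $1$\\
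$4$ & $3,7$ & $II^*$ & $1$ & $1$\\ \hline
$5$ & all & $II^*$ & $1$ & $1$\\ \hline
\end{tabular}
\qquad
\begin{tabular}[t]{|c|c|c|c|c|}
\hline
$v$ & $u\bmod 9$ & Type & $c_3$ & $\sigma_3$\\ \hline\hline
$0$ & $1,8$ & $III$ & $2$ & $1$\\
$0$ & $2,4$ & $II$ & $1$ & $1$\\
$0$ & $5,7$ & $II$ & $1$ & $-1$\\ \hline
$1$ & all & $II$ & $1$ & $\chi_{-3}(u)$\\ \hline
$2$ & $1,4,7$ & $IV$ & $3$ & $-1$\\
$2$ & $2,5,8$ & $IV$ & $1$ & $1$\\ \hline
$3$ & $1,8$ & $III^*$ & $2$ & $-1$\\
$3$ & $2,4$ & $IV^*$ & $3$ & $1$\\
$3$ & $5,7$ & $IV^*$ & $1$ & $-1$\\ \hline
$4$ & $1,4,7$ & $IV^*$ & $3$ & $1$\\
$4$ & $2,5,8$ & $IV^*$ & $1$ & $-1$\\ \hline
$5$ & all & $II^*$ & $1$ & $-\chi_{-3}(u)$\\ \hline
\end{tabular}
\medskip
\caption{Local data for $p=2$ and $p=3$}
\end{table}

\end{document}
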